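\documentclass[reqno]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\CH}{\mathcal{CH}^+}
\newcommand{\Hp}{\mathcal{H}^+}
\newcommand{\rd}{\partial}
\newcommand{\ml}{{m\ell}}
\newcommand{\om}{\omega}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Instability without genericity for the wave equation\\ in the interior of Kerr black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine exactly which solutions of $\Box_g\psi=0$ with smooth, compactly supported Cauchy data on a subextremal rotating Kerr spacetime are singular at the Cauchy horizon. Either $\psi$ vanishes identically outside the black hole after a finite advanced time and is smooth at the Cauchy horizon, or it has a non-zero power-law tail and is singular at every point of the Cauchy horizon. In the second case we compute the leading asymptotics at both horizons and deduce that $\psi\notin W^{s,p}_{loc}$ whenever $sp>1$. In particular, its non-degenerate energy is infinite. The second case occurs for all non-zero data supported in the exterior region. Earlier instability theorems required either matching upper and lower bounds along the event horizon or generic data.
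\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the behaviour at the Cauchy horizon of solutions to
\begin{equation}\label{wave}
\Box_g\psi=0
\end{equation}
on a Kerr spacetime with $0<|a|<M$. We call a real solution \emph{admissible} if it has smooth and compactly supported data on a complete two-ended Cauchy hypersurface $\Sigma_0$. We fix one of the two exterior regions. We write $\Hp$ for its future event horizon, $v$ for the advanced time, and $\CH$ for the component of the Cauchy horizon on which $v=\infty$. The following is an informal statement of our result; the precise one consists of Theorem \ref{main} and Corollary \ref{blowup}.

\begin{theorem}[Rough version of main theorem]\label{rough}
Every admissible solution $\psi$ satisfies exactly one of the following.
\begin{enumerate}[A)]
\item $\psi$ vanishes identically on and outside $\Hp$ for all large $v$, and extends smoothly to $\CH$.
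\item $v^n\psi|_{\Hp}$ converges to a non-zero function on $\Sp$ for some integer $n\geq3$. Near every point of $\CH$, the solution has infinite non-degenerate energy and lies in no space $W^{s,p}$ with $sp>1$.
\end{enumerate}
If the data are non-zero and supported in the exterior region, then B) holds.
\end{theorem}

The motivation comes from the strong cosmic censorship conjecture, which predicts that perturbations turn the smooth Cauchy horizon of Kerr into a singular boundary. For the model \eqref{wave}, Luk and Sbierski \cite[Theorem 3.2]{LS} proved that the non-degenerate energy is infinite under three hypotheses:
\begin{enumerate}[i)]
\item the energy flux through $\Hp\cap\{v\geq \mathrm V\}$ is $O(\mathrm V^{-q})$;
\item the flux associated with the Killing generator of $\CH$ is $\gtrsim \mathrm V^{-q-\delta}$, with the same $q$ and with $\delta<1$;
\item a second order flux is finite.
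\end{enumerate}
For admissible solutions, Theorem \ref{rough} replaces these by a condition that is necessary as well as sufficient: \emph{$\psi|_{\Hp}$ is not identically zero for all large $v$}. The conclusion is also stronger. It holds locally at each point of $\CH$, and it excludes $H^{1/2+\epsilon}$, $W^{1,1+\epsilon}$ and every H\"older class. There are solutions in case B) which violate i)--ii) for every choice of $q$ and $\delta$ (Remark \ref{rmk.LS}). On the other hand, \cite{LS} allows freely prescribed data on $\Hp$, which we do not treat.

\subsection{Previous results on the global Cauchy problem}

Singular solutions with data of non-compact support were constructed in \cite{McN,Sb15,DSR}. For compactly supported data, generic blow-up was first proved on Reissner--Nordstr\"om by Luk and Oh \cite{LO}; see \cite{Gl} for $W^{1,p}$ in that setting. The Kerr analogue was conjectured in \cite{LS} and is now known.

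\begin{theorem}[Hintz \cite{Hi}, Angelopoulos--Aretakis--Gajic \cite{AAG}, combined with \cite{LS}]\label{generic}
There is a non-zero linear functional $c$ of the data such that admissible solutions satisfy $\psi|_{\Hp}=cv^{-3}+o(v^{-3})$. If $c\neq0$, the non-degenerate energy of $\psi$ at $\CH$ is infinite.
\end{theorem}

Ma and Zhang \cite{MZ} computed the corresponding asymptotics in the interior and obtained a second proof of generic blow-up. The leading terms of the projections to $\ell=1$ and $\ell\geq2$ are found in \cite{AAG}. In the other direction, admissible solutions are bounded and continuous up to $\CH$ \cite{Fr,Hi17}. There are now also instability theorems for linearised gravity \cite{Sb23} and for the vacuum equations \cite{LS26,Gu}, which assume that a tail is present.

These blow-up results all rest on an assumed lower bound or on a particular coefficient being non-zero. For \eqref{wave} they leave open a subspace of finite codimension in the admissible solutions. One could hope to shrink that subspace by computing further terms of the tail, but one would still face solutions for which all the terms vanish. We compute the first non-zero term at whatever order it appears, and we prove that a solution with no such term is eventually zero in the exterior. To our knowledge neither statement was known.

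The closest rigidity results we know of concern Schwarzschild. Baskin and Wang \cite{BW} prove support theorems for radiation fields. Masaood \cite{Ma} constructs polynomially decaying solutions which induce no radiation on the event horizon, so one should not expect Theorem \ref{rough} to hold for general data of finite energy.

\subsection{Outline of the proof by example of a single mode}

Take the Fourier transform in $v$ and project to a spheroidal harmonic with indices $(m,\ell)$. The value $c(\om)$ of this mode on $\Hp$ has a branch point at $\om=0$. Going once around it changes $c$ by
\begin{equation}\label{intro.jump}
c(e^{2\pi i}\om)-c(\om)=\mathrm{const}\cdot M\,\om^{2\ell+2}\,d(\om)\,(1+o(1)),\qquad \mathrm{const}\neq0,
\end{equation}
where $d(\om)$ is a pairing of the data with a mode solution. Because the data have compact support, $d$ is \emph{holomorphic} at $\om=0$. If $d$ vanishes to finite order, there is a power-law tail. If $d\equiv0$, the mode sends no radiation to large $r$ at any frequency. When this happens for all modes, Holmgren's theorem gives A).

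The passage from $\Hp$ to $\CH$ multiplies $c$ by a holomorphic transmission coefficient. A conservation law shows that this coefficient has at most a simple zero at $\om=0$, so the tail survives.

It remains to rule out that infinitely many modes together cancel the tail or produce a slower one. At time $v$ only the frequencies $|\om|\leq v^{-1/2}$ and $\ell\leq v^{1/6}$ matter. In that range we compare $\psi$ with the solution of a Dirichlet problem on $\{r\leq v^{1/6}\}$, which is holomorphic in $\om$ and so has no tail. The comparison rests on one identity from which the real part of the frequency parameter drops out. It is therefore uniform in $m$ despite the ergoregion.

Several ingredients are taken from earlier work. The branch cut mechanism is due to Leaver \cite{Le}. For single modes on Kerr, the tails and a factorisation of the type \eqref{intro.jump} appear in the physics literature \cite{BO,Ho,CKO}, and the interior was analysed formally by Ori \cite{Or}. The use of the interior transmission coefficient at zero frequency goes back to \cite{GSNS} and was made rigorous in \cite{KSR,LOSR,Sb23}. The conservation law is the separated form of the one in \cite{LS}, and the identity just mentioned is a form of the red-shift estimate \cite{DR}. The only decay result that we quote is the upper bound of \cite{Hi}.

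\subsection{Outline of the paper}

Section \ref{sec.geom} introduces the geometry and the separated equation, and Section \ref{sec.main} states the main theorem. The upper bounds are proved in Section \ref{sec.stab} and the asymptotics in Section \ref{sec.instab}. Section \ref{sec.rigid} treats the solutions which have no tail.

\section{The subextremal Kerr spacetime}\label{sec.geom}

Let $\Delta=r^2-2Mr+a^2=(r-r_-)(r-r_+)$ with $r_-<M<r_+$, and let $\rho^2=r^2+a^2\cos^2\theta$. In Boyer--Lindquist coordinates the metric is given by
\begin{equation}\label{metric}
\rho^2g^{-1}=\Delta\,\rd_r\otimes\rd_r-\Delta^{-1}V\otimes V+\rd_\theta\otimes\rd_\theta+Z\otimes Z,
\end{equation}
where $V=(r^2+a^2)\rd_t+a\rd_\varphi$ and $Z=a\sin\theta\,\rd_t+(\sin\theta)^{-1}\rd_\varphi$. Let $r^*$ and $\bar r$ be primitives of $(r^2+a^2)/\Delta$ and $a/\Delta$, with $\bar r\to0$ as $r\to\infty$. Put
\[
v=t+r^*,\qquad v_-=r^*-t,\qquad \varphi_\pm=\varphi\pm\bar r .
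\]
In the coordinates $(v,r,\theta,\varphi_+)$ the metric is analytic on $\mathcal N=\R\times(r_-,\infty)\times\Sp$. This set is the union of the exterior $\mathcal E=\{r>r_+\}$, the event horizon $\Hp=\{r=r_+\}$ and the interior $\mathcal M=\{r<r_+\}$. The Cauchy horizon $\CH$ is the boundary $\{r=r_-\}$ attached to $\mathcal M$ in the coordinates $(v_-,r,\theta,\varphi_-)$.

We regard $\mathcal N$ as a subset of the two-ended globally hyperbolic Kerr spacetime. Admissibility does not depend on the Cauchy hypersurface. We take $\Sigma_0$ to be the union of the bifurcation sphere $\mathcal B$ and the slices $\{t=0\}$ of the two exteriors.

\subsection{Hypersurfaces and coordinates}

Let $\tau=v-r$ on $\mathcal N$ and $\tau_-=v_--r$ on $\mathcal M\cup\CH$. Their differentials have squared norm $-1-2Mr/\rho^2$, and both functions increase towards the future. Set
\[
\kappa=\frac{r_+-r_-}{2(r_-^2+a^2)},\qquad \Omega=\frac{a}{r_-^2+a^2},\qquad x=e^{-\kappa v},\qquad \vartheta=\varphi_+-\Omega v .
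\]
The functions $2\kappa r^*+\log(r-r_-)$ and $\bar r-\Omega r^*$ are smooth at $r_-$, and $v=2r^*-v_-$. Hence $x$ is a smooth positive multiple of $r-r_-$, and $(x,v_-,\theta,\vartheta)$ are regular coordinates near $\CH=\{x=0\}$. In these coordinates $\rd_{v_-}$ is the null generator of $\CH$.

In $\mathcal E$ define $r^\sharp$ by $dr^\sharp=\Delta^{-1}\sqrt{(r^2+a^2)^2-a^2\Delta}\,dr$. Then $r^\sharp-r^*$ is bounded, and $dt\pm dr^\sharp$ are causal by \eqref{metric}. Thus $|dr^\sharp|\leq|dt|$ along causal curves, and for admissible $\psi$ there is a constant $C$ such that
\begin{align}
\supp\psi\cap\mathcal E&\subset\{r^*\leq|t|+C\},\label{speed1}\\
\supp\psi\cap\mathcal E&\subset\{r^*\geq-|t|-C\}\qquad\text{if the data vanish near }\mathcal B.\label{speed2}
\end{align}

\subsection{The wave equation and a decay estimate}

Let $\mathcal P=\rho^2\Box_g$, and let $Q=\Delta_{\Sp}+2a\rd_t\rd_\varphi+a^2\sin^2\theta\,\rd_t^2$ be Carter's operator. Then
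\begin{equation}\label{P}
\mathcal P=\rd_r\Delta\rd_r-\Delta^{-1}V^2+Q\qquad\text{and}\qquad \mathcal P=\rd_r\Delta\rd_r+2V\rd_r+2r\rd_v+Q
\end{equation}
in Boyer--Lindquist coordinates and in $(v,r,\theta,\varphi_+)$ respectively. We use the latter coordinates unless we say otherwise. In them $\rd_t=\rd_v$ and $\rd_\varphi=\rd_{\varphi_+}$. The operators $\rd_t$, $\rd_\varphi$ and $Q$ commute with $\mathcal P$.

Fix a smooth function $\chi=\chi(\tau)$ which equals $0$ for $\tau\leq0$ and $1$ for $\tau\geq1$.

\begin{lemma}\label{reduction}
Let $\psi$ be admissible. There is a $v_0$ with the following property. For each $\tau_0\in\R$ there is an $F\in C_c^\infty(\mathcal N)$, supported in $\{\tau\geq0\}$ and equal to $\mathcal P(\chi\psi)$ on $\{r\geq r_+\}$, such that the forward solution of $\mathcal P\phi=F$ equals $\psi$ on
$\{v\geq v_0\}\cap(\{r\geq r_+\}\cup\{\tau_-\leq\tau_0\})$.
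\end{lemma}

\begin{proof}
On $\{\tau\leq1,\ v\geq v_0\}$ we have $r\geq v_0-1$ and $r^*-|t|\geq\min(v_0,2r^*-r-1)$. By \eqref{speed1}, $\psi$ vanishes there if $v_0$ is large. So $\chi\psi=\psi$ for $v\geq v_0$, and $v$ and $r$ are bounded on the support of $F_0=\mathcal P(\chi\psi)$.

Let $F=\zeta(r)F_0$, where $\zeta=0$ near $r_-$ and $\zeta=1$ for $r\geq r_1$. If $r_1$ is close enough to $r_-$, then $\tau_-=2r^*-v-r>\tau_0$ on $\supp(F_0-F)$. The causal future of this set lies in $\mathcal M\cap\{\tau_->\tau_0\}$, and $\phi=\chi\psi$ outside that future.
\end{proof}

From now on $F$ denotes any function in $C_c^\infty(\mathcal N)$ supported in $\{\tau\geq0\}$, and $\phi$ denotes the forward solution. We fix $R>r_+$ such that $F=0$ for $r\geq R$. Implicit constants may depend on $F$.

\begin{theorem}[Hintz {\cite[Theorem 1.2 and its version with forcing in Section 4]{Hi}}]\label{hintz}
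Let $t_*$ be the time function of \cite{Hi} on $\{r\geq M\}$, which differs from $v$ by a function of $r$, translated so that $\phi=0$ for $t_*\leq1$. Then $|\phi|\lesssim t_*^{-2}(t_*+r)^{-1}$. The same bound holds after applying any product of $t_*\rd_{t_*}$, $r\rd_r$ and rotation vector fields.
\end{theorem}

We need only two consequences:
\begin{align}
|\rd^\alpha\rd_v^j\phi|&\lesssim(1+|v|)^{-3-j}&&\text{for all $\alpha,j$, locally uniformly in $r\geq M$},\label{H1}\\
\int_\R\sup_{\Sp}|\phi|\,dv&\lesssim r^{-1}&&\text{uniformly in $r\geq M$}.\label{H2}
\end{align}

\subsection{Separation of variables at low frequency}\label{sec.sep}

We write $\hat\phi(\om)=\int e^{i\om v}\phi\,dv$. For $r\geq M$ this is holomorphic in $\im\om>0$ and continuous in $\im\om\geq0$. The number $\epsilon_0>0$ below is small and depends only on $M$ and $a$.

On functions of azimuthal number $m$, the eigenvalues $\ell(\ell+1)$, $\ell\geq|m|$, of $-\Delta_{\Sp}$ are simple and at least $2$ apart. By analytic perturbation theory \cite[Chapter VII]{Ka}, for complex $|\om|<\epsilon_0$ the operator $-\Delta_{\Sp}+a^2\om^2\sin^2\theta$ has holomorphic eigenvalues and eigenfunctions
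\[
\lambda_\ml(\om)=\ell(\ell+1)+O(\om^2),\qquad Y_\ml(\om)=S_\ml(\om,\theta)e^{im\varphi_+},\qquad \int_{\Sp}S_\ml^2=1 .
\]
The error term and $\|Y_\ml\|_{L^2}$ are bounded uniformly in $m$ and $\ell$. For real $\om$ the $S_\ml$ are real and the $Y_\ml$ form an orthonormal basis. For a function $G$ on $\Sp$ put $G_\ml=\int_{\Sp}GS_\ml e^{-im\varphi_+}$. Elliptic regularity and integration by parts give
\begin{equation}\label{sph}
\|Y_\ml\|_{L^\infty}\lesssim(\ell+1)^2,\qquad |G_\ml|\lesssim_k(\ell+1)^{-2k}\|G\|_{C^{2k}} .
\end{equation}

Let $K=(r^2+a^2)\om-am$ and $\Lambda=\lambda_\ml-2am\om$. By \eqref{P}, $u=\hat\phi_\ml$ solves
\begin{equation}\label{ode}
(\Delta u')'-2iKu'-(2i\om r+\Lambda)u=f
\end{equation}
with $f=f_\ml:=\hat F_\ml$. The point $r_+$ is a regular singular point with exponents $0$ and $2iK(r_+)/\Delta'(r_+)$. The second exponent has real part $O(\epsilon_0)$, so it is not a positive integer. Therefore, for smooth $f$, there is exactly one smooth solution on $(r_-,\infty)$, or on $[r_+,\infty)$, with a given value at $r_+$. It depends holomorphically on parameters.

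Let $u_\ml$ be the solution with $f=0$ and value $1$ at $r_+$. Let $w_\ml$ be the solution with $f=f_\ml$ and value $0$ at $r_+$. Both are holomorphic in $|\om|<\epsilon_0$, and
\begin{equation}\label{split}
\hat\phi_\ml=c_\ml u_\ml+w_\ml,\qquad c_\ml(\om):=\hat\phi_\ml(\om,r_+)\qquad(\im\om\geq0).
\end{equation}
At $\om=0$ the operator in \eqref{ode} acts triangularly on polynomials, with diagonal entries $k(k+1)-\ell(\ell+1)$. Hence $u_\ml(0,r)$ is a polynomial of degree exactly $\ell$. We denote its leading coefficient by $\beta_\ml\neq0$.

For $r>r_+$ let $E=e^{i\om r^*-im\bar r}$. The substitution $u=EU$ turns \eqref{ode} into
\begin{equation}\label{odeBL}
(\Delta U')'+\big(K^2/\Delta-\Lambda\big)U=f/E .
\end{equation}
We write $W[U_1,U_2]=\Delta(U_1U_2'-U_1'U_2)$ and define
\begin{equation}\label{d}
d_\ml(\om):=\int_{r_+}^\infty E^{-2}u_\ml f_\ml\,dr=W[u_\ml/E,\,w_\ml/E]\big|_{r\geq R}\,.
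\end{equation}
The two expressions agree because the Wronskian tends to zero at $r_+$ and its derivative is the integrand. The function $d_\ml$ is holomorphic in $|\om|<\epsilon_0$.

\section{The main theorem}\label{sec.main}

Let $\psi$ be admissible. The functions \eqref{d} involve only the restriction of $F$ to $\{r\geq r_+\}$, which is $\mathcal P(\chi\psi)$. They are thus determined by $\psi$ on a compact set. Define
\begin{equation}\label{n}
n_\ml=2\ell+3+\operatorname{ord}_{\om=0}d_\ml,\qquad n_+=\min_{m,\ell}n_\ml,\qquad n_-=\min_{m,\ell}\,(n_\ml+\delta_{m0}),
\end{equation}
where the order of the zero function is $\infty$ and $\delta_{m0}$ is the Kronecker symbol.

\begin{theorem}\label{main}
Let $0<|a|<M$ and let $\psi$ be an admissible solution of \eqref{wave}.
\begin{enumerate}[A)]
\item If $n_+=\infty$, then $\psi=0$ on $\{r\geq r_+,\ v\geq v_0\}$ for some $v_0$, and $\psi$ extends smoothly to $\mathcal M\cup\CH$.
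\item If $n_+<\infty$, there are non-zero finite linear combinations $Y_\pm$ of spherical harmonics such that, for every $\epsilon>0$ and as $v\to\infty$,
\begin{align}
\psi|_{\Hp}&=v^{-n_+}\,Y_+(\theta,\varphi_+)+O(v^{-n_+-1+\epsilon}),\label{asH}\\
x\rd_x\psi&=v^{-n_-}\,Y_-(\theta,\vartheta+\Omega v)+O(v^{-n_--1+\epsilon}).\label{asCH}
\end{align}
In \eqref{asCH} the derivative is taken in the regular coordinates $(x,v_-,\theta,\vartheta)$, so that $v=\kappa^{-1}|\log x|$. The error is uniform for $v_-$ in compact sets.
\end{enumerate}
Moreover, B) holds whenever the data vanish near $\mathcal B$ and do not vanish identically on $\Sigma_0\cap\mathcal E$.
\end{theorem}

The functions $Y_\pm$ are given explicitly in \eqref{Yplus} and \eqref{Yminus}.

\begin{corollary}\label{blowup}
In case B), let $\mathsf p$ be any point of $\CH$ and $\mathcal U$ any neighbourhood of $\mathsf p$. Then
\[
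\psi\notin W^{s,p}(\mathcal U\cap\mathcal M)\qquad\text{for all }1\leq p\leq\infty,\ s>1/p .
\]
If $\Sigma$ is a smooth spacelike hypersurface through $\mathsf p$, the non-degenerate energy of $\psi$ on $\Sigma\cap\mathcal U\cap\mathcal M$ is infinite.
\end{corollary}

\begin{proof}
Since $Y_-$ is analytic and non-zero, it vanishes identically on at most finitely many circles of latitude. Choose $(\theta_0,\vartheta_0)$ close to the angular position of $\mathsf p$ and off these circles. As $\Omega\neq0$, there is an arithmetic progression $v_k\to\infty$ along which $Y_-(\theta_0,\vartheta_0+\Omega v_k)$ is a non-zero constant. Let $x_k=e^{-\kappa v_k}$.

By \eqref{asCH} there are $c_1>0$, an interval $I$ around $v_-(\mathsf p)$ and a disc $\mathcal D$ around $(\theta_0,\vartheta_0)$ such that, for large $k$, the function $\rd_x\psi$ has one sign and
\begin{equation}\label{box}
|\rd_x\psi|\geq c_1x_k^{-1}v_k^{-n_-}\qquad\text{on }[x_k,(1+2c_1)x_k]\times I\times\mathcal D\subset\mathcal U .
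\end{equation}
By Sobolev embedding it suffices to treat $1/p<s\leq1$. If $\psi\in W^{s,p}$, then $\|\psi(x+h,\cdot)-\psi\|_{L^p}\lesssim h^s$ on a smaller neighbourhood. For $h=c_1x_k$, \eqref{box} bounds this norm below by a multiple of $x_k^{1/p}v_k^{-n_-}$. This is a contradiction for large $k$.

Since $\rd_{v_-}$ is null at $\mathsf p$, the hypersurface $\Sigma$ is locally a graph over $(x,\theta,\vartheta)$. Its non-degenerate energy density controls $|\rd_x\psi|^2$. By \eqref{box} the energy is $\gtrsim x_k^{-1}v_k^{-2n_-}$ for all large $k$.
\end{proof}

\begin{remark}[Both cases occur]
Data on a Cauchy hypersurface passing through the black hole, with support inside $\mathcal M$, give solutions of type A). Theorem \ref{generic} corresponds to $n_+=3$ and $n_-=4$. Replacing $\phi$ by $\rd_v\phi$ multiplies each $d_\ml$ by $-i\om$, so every $n_+\geq3$ occurs.
\end{remark}

\begin{remark}[Comparison with the criterion of Luk and Sbierski]\label{rmk.LS}
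Take non-zero data supported in $\mathcal E$ which are axisymmetric and odd under $\theta\mapsto\pi-\theta$. By \eqref{asH} and the Poincar\'e inequality on $\Sp$, the flux in hypothesis i) is $\gtrsim\mathrm V^{1-2n_+}$. The flux in hypothesis ii) is a multiple of $\int(\rd_v\psi)^2$, which is $\lesssim\mathrm V^{-1-2n_+}$ by the previous remark. So i) and ii) would force $\delta\geq2$, and \cite[Theorem 3.2]{LS} applies to none of these solutions.
\end{remark}

\begin{remark}[The threshold $s=1/p$ is sharp]
By Propositions \ref{interior} and \ref{radiation} below, $\psi$, $x\rd_x\psi$, $\rd_{v_-}\psi$ and the angular derivatives of $\psi$ are $O(x^{-\epsilon})$ for every $\epsilon>0$. By interpolation, the piece of $\psi$ localised to $x\sim2^{-j}$ has $W^{s,p}$ norm $O(2^{j(s-1/p+\epsilon)})$. Hence $\psi\in W^{s,p}_{loc}$ up to $\CH$ for $0\leq s<1/p$.
\end{remark}

\section{Stability estimates}\label{sec.stab}

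\subsection{Weighted estimates in the interior}

\begin{proposition}\label{interior}
For all $\epsilon>0$ and all integers $j,k\geq0$ and $0\leq\nu\leq j+1$,
\[
\|v^\nu\rd_v^j\phi(\cdot,r,\cdot)\|_{H^k(\R\times\Sp)}\lesssim(r-r_-)^{-\epsilon},\qquad r_-<r\leq r_+ .
\]
\end{proposition}

\begin{proof}
For $r\geq M$ this follows from \eqref{H1}. For $r\leq M$ we work in Boyer--Lindquist coordinates, with norms in $L^2(\R_t\times\Sp)$. On compact subintervals of $(r_-,M]$ the equation is uniformly hyperbolic with $r$ as time, so the norms below are finite. If $\mathcal P\Phi=G$, put
\[
\mathbb E(r)=\|\Delta\rd_r\Phi\|^2+\|V\Phi\|^2+|\Delta|\big(\|\rd_\theta\Phi\|^2+\|Z\Phi\|^2\big).
\]
Using \eqref{P} and $-\langle Q\Phi,\Phi\rangle=\|\rd_\theta\Phi\|^2+\|Z\Phi\|^2$, we find
\[
\mathbb E'=2\langle\Delta\rd_r\Phi,G\rangle+4r\langle V\Phi,\rd_t\Phi\rangle-\Delta'\big(\|\rd_\theta\Phi\|^2+\|Z\Phi\|^2\big).
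\]
Here $\Delta'\leq0$ and $\rho^2\rd_t=V-a\sin\theta\,Z$. Hence $-\mathbb E'\leq2\mathbb E^{1/2}\|G\|+C|\Delta|^{-1/2}\mathbb E$. As $|\Delta|^{-1/2}$ is integrable,
\[
\|\Delta\rd_r\Phi(r)\|\lesssim\mathbb E(M)^{1/2}+\int_r^M\|G\|\,dr' .
\]
So $\|G\|\lesssim|\Delta|^{-1-\epsilon}$ implies $\|\Phi\|\lesssim|\Delta|^{-\epsilon}$. The same implication holds with all $H^k$ norms, since $\mathcal P$ commutes with $Q-2a\rd_t\rd_\varphi+\rd_t^2$, which is uniformly elliptic on $\R\times\Sp$.

We apply this to $\Phi=t^\nu\rd_t^j\phi$, by induction on $\nu$. The norms at $r=M$ are finite by \eqref{H1}. The commutator $[\mathcal P,t^\nu]\rd_t^j\phi$ is $\Delta^{-1}$ times a combination, with smooth coefficients depending on $(r,\theta)$, of the functions $t^{\nu'}\rd_t^j\phi$ with $\nu'<\nu$ and their $\rd_t$ and $\rd_\varphi$ derivatives. So the induction closes. Finally, passing from $t$ to $v=t+r^*$ costs a power of $|\log(r-r_-)|$.
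\end{proof}

Let $L=\Delta\rd_r+2V$. This is a principal null vector field, and $Lv_-=0$.

\begin{proposition}\label{radiation}
The limit $\Psi(v,\theta,\varphi_+)=\lim_{r\to r_-}L\phi$ exists, and $|L\phi-\Psi|\lesssim(r-r_-)^{1/2}$ on $\mathcal M$. If $G$ is $\Psi$ or $\phi|_{\Hp}$, then $\hat G$ decays rapidly as $\om\to\pm\infty$, and
\begin{equation}\label{conormal}
\|\rd_\om^j\hat G(\om)\|_{C^k(\Sp)}\lesssim_{j,k}|\om|^{-j},\qquad\om\in\R\setminus\{0\}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{P}, $\rd_r(L\phi)=F+2r\rd_v\phi-Q\phi$. We integrate in $r$ and use Proposition \ref{interior} with $\epsilon=1/2$. This gives convergence at the stated rate in each of the norms of that proposition. It follows that $(v\rd_v)^jG$ and $\rd_v^jG$ lie in $L^1(\R;C^k(\Sp))$ for all $j$ and $k$, which gives the claims on $\hat G$.
\end{proof}

\subsection{The radial equation in the interior}

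For $\mu\in\R$ put $q=\mu-\Lambda-2i\om r$ and $e=\mu|u|^2-\Delta|u'|^2$. Multiplying \eqref{ode} by $2\bar u'$ and taking the real part gives
\begin{equation}\label{identity}
e'=(\Delta'+4\im K)|u'|^2-2\re\big((f-qu)\bar u'\big).
\end{equation}
The real part of $K$, which is large when $m$ is large, does not appear.

\begin{lemma}\label{T}
Let $|\om|<\epsilon_0/(\ell+1)$, let $f$ be smooth and bounded on $(r_-,r_+]$, and let $u$ be a smooth solution of \eqref{ode} there. Then $\mathcal Tu:=\lim_{r\to r_-}(\Delta u'-2iKu)$ exists, and uniformly in $m$ and $\ell$
\[
|\mathcal Tu|\lesssim(\ell+1)^2\big(|u(r_+)|+\|f\|_{L^\infty}\big).
\]
If $u(r_+)$ and $f$ are holomorphic in $\om$, then so is $\mathcal Tu$.
\end{lemma}

\begin{proof}
Take $\mu=\ell(\ell+1)+1$. Then $|q|\lesssim1$ and $e=\mu|u|^2+|\Delta||u'|^2$. For $r\geq(M+r_+)/2$ the coefficient $\Delta'+4\im K$ has a positive lower bound, so \eqref{identity} gives $-e'\lesssim e+|f|^2$. For smaller $r$ we use $|u'|^2\leq e/|\Delta|$ and $\im K=O(\epsilon_0)$ to get
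\[
-e'\leq\Big(\frac{3/2}{r-r_-}+C|\Delta|^{-1/2}\Big)e+C|\Delta|^{-1/2}|f|^2 .
\]
Since $e(r_+)=\mu|u(r_+)|^2$, Gronwall's inequality gives $|u|\lesssim(r-r_-)^{-3/4}(|u(r_+)|+\|f\|_{L^\infty})$. This bound is integrable. All the claims follow by integrating $(\Delta u'-2iKu)'=f+(\Lambda-2i\om r)u$ from $r_+$.
\end{proof}

For real $\om$ in this range, Proposition \ref{radiation} and \eqref{split} give
\begin{equation}\label{Psihat}
\hat\Psi_\ml=\mathcal T\hat\phi_\ml=\mathfrak t_\ml\,c_\ml+\mathcal Tw_\ml,\qquad\mathfrak t_\ml(\om):=\mathcal Tu_\ml .
\end{equation}

\subsection{High angular frequencies}

The next proposition says that, for large $\ell$, the mode $\hat\phi_\ml$ is very close to a function which is holomorphic at $\om=0$.

\begin{proposition}\label{high}
For every $N$ there are $\ell_0$ and $X_0$ with the following property. If $X\geq X_0$, $\ell_0\leq\ell\leq X$ and $|m|\leq\ell$, then \eqref{ode} with $f=f_\ml$ has a smooth solution $w^X_\ml$, holomorphic in $|\om|<X^{-3}$, such that
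\[
|w^X_\ml(\om,r_+)|\lesssim\|f_\ml\|_{L^\infty},\qquad\text{and}\qquad|c_\ml(\om)-w^X_\ml(\om,r_+)|\lesssim X^{-N}\quad\text{for real }\om .
\]
The constants are independent of $X$, $m$ and $\ell$.
\end{proposition}

\begin{proof}
\underline{Step One: the Dirichlet problem.} Take $\mu=\ell(\ell+1)\geq1$. On $[r_+,X]$ we have $|q|\lesssim X^{-2}$, $|\im K|\lesssim X^{-1}$ and $\Delta'\geq r_+-r_-=:4c_0$. For large $X$, \eqref{identity} gives
\[
e'\geq2c_0|u'|^2-C|f|^2-CX^{-4}|u|^2 .
\]
We integrate over $[r_+,r_1]$, where $r_1\leq X$, and absorb the last term using
\begin{equation}\label{sup}
\sup_{[r_+,r_1]}|u|^2\leq2|u(r_1)|^2+2X\int_{r_+}^{r_1}|u'|^2 .
\end{equation}
Since $e(r_1)\leq\mu|u(r_1)|^2$, we obtain
\begin{equation}\label{dirichlet}
\mu|u(r_+)|^2+c_0\int_{r_+}^{r_1}|u'|^2\leq2\mu|u(r_1)|^2+C\int_{r_+}^{r_1}|f|^2 .
\end{equation}
For $y=|u_\ml|^2$, the inequalities \eqref{dirichlet} and \eqref{sup} give
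\begin{equation}\label{y}
\tfrac12\leq y(r)\lesssim X^3y(X)\qquad\text{on }[r_+,X].
\end{equation}
In particular $u_\ml(X)\neq0$, and we may set
\[
w_\ml^X=w_\ml-\frac{w_\ml(X)}{u_\ml(X)}\,u_\ml .
\]
This solution vanishes at $X$. The first bound follows from \eqref{dirichlet} with $r_1=X$, since $f_\ml=0$ for $r\geq R$.

\underline{Step Two: growth of $u_\ml$.} Let $\om$ be real. Then $|K|\leq(1+|a|)\ell$ on $[r_+,X]$. So there is an $R_1>r_+$, depending only on $M$ and $a$, such that $\Lambda-K^2/\Delta\geq\mu/2$ on $[R_1,X]$. Since $|E|=1$, equation \eqref{odeBL} gives $(\Delta y')'\geq\mu y$ on this interval.

Let $A=4N+6$ and $b=(r/X)^A+(R_1/r)^A$. If $\ell_0$ is large in terms of $A$, then $(\Delta b')'\leq\mu b$. The maximum principle gives $y\leq b\sup_{[R_1,X]}y$. We evaluate this at $r=X^{1/2}$ and use \eqref{y}:
\[
1\lesssim X^{3-A/2}y(X),\qquad\text{that is,}\qquad|u_\ml(X)|\gtrsim X^N .
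\]
Finally, $\hat\phi_\ml-w_\ml^X$ is a multiple of $u_\ml$, and its value at $X$ is $\hat\phi_\ml(\om,X)$. That value is bounded by \eqref{H2}, which gives the second bound.
\end{proof}

\section{Instability estimates}\label{sec.instab}

In Sections \ref{sec.ext} and \ref{sec.int} the pair $(m,\ell)$ is fixed. Constants, and the size of the neighbourhood of $\om=0$, may depend on it.

\subsection{From infinity to the event horizon}\label{sec.ext}

\begin{proposition}\label{low}
For small $\om$ with $0\leq\arg\om\leq\pi$, the function $c_\ml$ is a convergent power series in $\om$ and $\om\log\om$:
\begin{equation}\label{series}
c_\ml(\om)=\sum_{0\leq k\leq j}c_{jk}\,\om^j\log^k\om .
\end{equation}
If $d_\ml\equiv0$, no logarithms occur. Otherwise the only term with $k\geq1$ and $j\leq n_\ml-1$ is
\begin{equation}\label{B}
B_\ml\,\om^{n_\ml-1}\log\om,\qquad B_\ml=\frac{4M\,d^0_\ml}{\beta_\ml^2\,((2\ell+1)!!)^2}\neq0,
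\end{equation}
where $d^0_\ml$ is the first non-zero Taylor coefficient of $d_\ml$.
\end{proposition}

We first construct the outgoing solution. In the variable $z=\om r$, the homogeneous equation \eqref{odeBL} reads
\begin{equation}\label{odez}
\rd_z(D\,\rd_zJ)+\Big(\frac{(z^2+a^2\om^2-am\om)^2}{D}-\Lambda\Big)J=0,\qquad D=z^2-2M\om z+a^2\om^2 .
\end{equation}
The coefficients are holomorphic for $|z|>r_+|\om|$, including at $\om=0$. For $D^{1/2}J$ the equation has the form $\rd_z^2+1+4M\om/z+O(z^{-2})$.

The usual Volterra iteration at an irregular singular point \cite[Chapter 7]{Ol} gives a unique solution with
\[
J(\om,z)=e^{iz}z^{-1+2iM\om}(1+O(z^{-1}))\qquad\text{as }z\to+i\infty .
\]
Every solution which is not a multiple of $J$ grows exponentially in that direction. The iteration converges uniformly in $\om$, so $J$ is holomorphic in $\om$ on a full disc. We continue $J$ to the logarithmic cover of $\{|z|>r_+|\om|\}$. At $\om=0$ it is the spherical Hankel function
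\begin{equation}\label{hankel}
h(z)=\frac{e^{iz}}z\sum_{k=0}^\ell\frac{(\ell+k)!}{k!(\ell-k)!}\Big(\frac i{2z}\Big)^k=\gamma z^{-\ell-1}(1+O(z)),\qquad\gamma=i^\ell(2\ell-1)!! .
\end{equation}
For $\om$ on the logarithmic cover of a punctured disc put
\[
\mathcal J(\om,r)=J(\om,\om r),\qquad\mathcal J^\circ(\om,r)=\mathcal J(e^{2\pi i}\om,r),\qquad U=u_\ml/E .
\]

\begin{lemma}\label{stokes}
$W[\mathcal J,\mathcal J^\circ]=-8\pi iM(-1)^\ell+O(\om)$.
\end{lemma}

\begin{proof}
We have $W[\mathcal J,\mathcal J^\circ]=\sigma(\om)/\om$, where $\sigma=D(J\rd_zJ^\circ-J^\circ\rd_zJ)$ and $J^\circ(\om,z)=J(\om,e^{2\pi i}z)$. The function $\sigma$ is holomorphic, and $\sigma(0)=0$ because $h$ is single valued.

Let $\mu=\ell(\ell+1)$ and $J_1=\rd_\om J|_{\om=0}$. When we differentiate \eqref{odez} in $\om$, the terms containing $am$ cancel, and
\[
(z^2J_1')'+(z^2-\mu)J_1=2M\big((zh')'-zh\big).
\]
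Now $\sigma'(0)$ is the increment of $z^2(hJ_1'-h'J_1)$ around the unit circle. Hence
\[
\sigma'(0)=2M\oint h\big((zh')'-zh\big)\,dz=-2M\oint z(h'^2+h^2)\,dz .
\]
Multiplying the equation for $h$ by $h/z$ and integrating gives $\oint zh'^2\,dz=\oint(z-\mu/z)h^2\,dz$. With $\xi=zh$ we therefore have
\begin{equation}\label{residue}
\sigma'(0)=-2M\oint\Big(\frac2z-\frac\mu{z^3}\Big)\xi^2\,dz .
\end{equation}

The function $\xi(z)-(-1)^\ell\xi(-z)$ solves $\xi''+(1-\mu z^{-2})\xi=0$, whose exponents at $0$ are $-\ell$ and $\ell+1$. It has the parity of $z^{\ell+1}$, so it is $O(z^{\ell+1})$. Squaring it shows that the even part of $\xi^2$ is
\[
(-1)^\ell\xi(z)\xi(-z)+O(z^{2\ell+2}).
\]
By \eqref{hankel}, $\xi(z)\xi(-z)$ is a polynomial in $1/z$ with constant term $1$. So the coefficient of $z^0$ in $\xi^2$ is $(-1)^\ell$. The coefficient of $z^2$ vanishes if $\ell\geq1$, while $\mu=0$ if $\ell=0$. Thus \eqref{residue} equals $-8\pi iM(-1)^\ell$.
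\end{proof}

\begin{lemma}\label{matching}
The Cauchy data of $\om^{\ell+1}\mathcal J$ at $r=R$ are convergent power series in $\om$ and $\om\log\om$. As $\om\to0$ with bounded argument,
\[
\om^{\ell+1}W[U,\mathcal J]\to-(2\ell+1)\beta_\ml\gamma\neq0 .
\]
\end{lemma}

\begin{proof}
\underline{Step One: an upper bound.} For $R\leq r\leq1/|\om|$, the vector $\mathbf y=(\mathcal J,r\rd_r\mathcal J)$ satisfies
\begin{equation}\label{system}
r\rd_r\mathbf y=\left[\begin{pmatrix}0&1\\ \ell(\ell+1)&-1\end{pmatrix}+O\big(r^{-1}+|\om|r\big)\right]\mathbf y .
\end{equation}
The constant matrix has eigenvalues $\ell$ and $-\ell-1$, and the integral of the error against $dr/r$ is uniformly bounded. At $r=1/|\om|$ we have $|z|=1$, so $\mathbf y$ is bounded there if $\arg\om$ is bounded. Gronwall's inequality in an eigenbasis gives
\begin{equation}\label{Jbound}
|\mathbf y|\lesssim|\om r|^{-\ell-1}.
\end{equation}

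\underline{Step Two: monodromy.} Let $\mathsf M(\om)$ be the monodromy matrix of the homogeneous equation \eqref{odeBL} around the circle $|r|=R$. It is holomorphic at $\om=0$. For $\om=0$ the solutions
\[
U_0=e^{im\bar r}u_\ml(0,r)\sim\beta_\ml r^\ell\qquad\text{and}\qquad U_0\int_r^\infty\frac{dr'}{\Delta U_0^2}
\]
are meromorphic at $r=\infty$. So $\mathsf M(0)$ is the identity, and $\mathsf M=\exp(2\pi i\om\mathsf B(\om))$ with $\mathsf B$ holomorphic.

By the definition of $\mathcal J$, we have $\mathbf y(e^{2\pi i}\om,R)=\mathsf M(\om)\mathbf y(\om,R)$. Hence
\[
\om^{\ell+1}\exp\big(-\om\log\om\,\mathsf B(\om)\big)\,\mathbf y(\om,R)
\]
is single valued. It is bounded by \eqref{Jbound}, and therefore holomorphic at $0$. This proves the first claim.

\underline{Step Three: the limit.} By Step Two, $\om^{\ell+1}\mathcal J$ converges to a solution $\mathcal J_0$ of the equation with $\om=0$. By \eqref{Jbound}, $\mathcal J_0=\gamma'r^{-\ell-1}+O(r^{-\ell-2})$ for some $\gamma'$.

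Let $\alpha=(\om r)^{\ell+1}(\ell\mathcal J-r\rd_r\mathcal J)/(2\ell+1)$, with $\om>0$. By \eqref{system} and \eqref{Jbound}, $|r\rd_r\alpha|\lesssim r^{-1}+\om r$. So the values of $\alpha$ at $r=r_1$ and at $r=z_1/\om$ differ by $O(r_1^{-1}+z_1)$. Let first $\om\to0$, and then $r_1\to\infty$ and $z_1\to0$. The two values tend to $\gamma'$ and, by \eqref{hankel}, to $\gamma$. Thus $\gamma'=\gamma$, and evaluating $W[U_0,\mathcal J_0]$ at infinity completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{low}]
Let $\om$ be small and positive imaginary. Since $\phi$ is supported in $\{v\geq r\}$, \eqref{H2} gives $|\hat\phi_\ml|\lesssim e^{-r\im\om}$. Thus $\hat\phi_\ml/E$ grows at most polynomially in $r$, and so
\begin{equation}\label{outgoing}
W[\hat\phi_\ml/E,\mathcal J]=0\qquad\text{for }r\geq R .
\end{equation}
By \eqref{split},
\[
c_\ml=-\frac{W[w_\ml/E,\mathcal J]}{W[U,\mathcal J]}\bigg|_{r=R}.
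\]
By Lemma \ref{matching} the right-hand side has an expansion \eqref{series}. By analyticity and continuity, the formula holds for all small $\om$ with $0\leq\arg\om\leq\pi$. We use it to continue $c_\ml$ to the logarithmic cover.

The Pl\"ucker identity for four vectors in $\C^2$, together with \eqref{d} and the two lemmas, gives
\[
c_\ml(e^{2\pi i}\om)-c_\ml(\om)=-\frac{d_\ml\,W[\mathcal J,\mathcal J^\circ]}{W[U,\mathcal J]\,W[U,\mathcal J^\circ]}
=\frac{8\pi iM\,\om^{2\ell+2}\,d_\ml(\om)}{\beta_\ml^2((2\ell+1)!!)^2}\,(1+o(1)).
\]
The left-hand side equals $\sum c_{jk}\om^j\big((\log\om+2\pi i)^k-\log^k\om\big)$. Comparing the two expansions proves the proposition.
\end{proof}

\subsection{From the event horizon to the Cauchy horizon}\label{sec.int}

\begin{proposition}\label{transmission}
If $m\neq0$, then $\mathfrak t_\ml(0)\neq0$. If $m=0$, then $\mathfrak t_\ml$ has a simple zero at $\om=0$.
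\end{proposition}

\begin{proof}
Let $\om$ be real and small, and let $u=u_\ml$. By \eqref{ode}, the quantity $\im(\Delta\bar uu')-K|u|^2$ is independent of $r$. Its value at $r_+$ is $-K(r_+)$. Hence
\[
|\Delta u'-2iKu|^2=|\Delta u'|^2+4K(r)K(r_+),
\]
and so $|\mathfrak t_\ml|^2\geq4K(r_-)K(r_+)$. For $m\neq0$ this gives $|\mathfrak t_\ml(0)|\geq2|am|$. For $m=0$ it gives $|\mathfrak t_\ml|\gtrsim|\om|$. In that case $\mathfrak t_\ml(0)=0$, because at $\om=0$ the function $u$ is a polynomial and $K=0$.
\end{proof}

We write $\mathfrak t^0_\ml$ for the first non-zero Taylor coefficient of $\mathfrak t_\ml$.

\subsection{Summing the modes}

We now prove part B) of Theorem \ref{main}. Let $G$ be $\phi|_{\Hp}$ or $\Psi$. Fix $N$ large in terms of $n_\pm$, and take $\ell_0\geq n_-$ as in Proposition \ref{high}. For large $v$ put
\[
X=v^{1/6},\qquad\varpi=X^{-3}=v^{-1/2},\qquad\eta_\varpi(\om)=\eta(\om/\varpi),
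\]
where $\eta\in C_c^\infty((-\frac12,\frac12))$ equals $1$ near $0$. We split $G(v)=\frac1{2\pi}\int e^{-i\om v}\hat G\,d\om$ into four parts. All estimates are uniform on $\Sp$.

\begin{enumerate}
\item \emph{The part $(1-\eta_\varpi)\hat G$.} Integrating by parts $j\geq2$ times and using \eqref{conormal}, we bound its contribution by $v^{-j}\varpi^{1-j}$. This decays faster than any power of $v$. In what remains we expand $\hat G=\sum\hat G_\ml Y_\ml$.

\item \emph{The modes $\ell>X$.} By \eqref{conormal} and \eqref{sph}, their sum decays faster than any power of $X$.

\item \emph{The modes $\ell_0\leq\ell\leq X$.} We replace $\hat G_\ml$ by $w^X_\ml(\om,r_+)$ if $G=\phi|_{\Hp}$, and by $\mathcal Tw^X_\ml$ if $G=\Psi$. There are $O(X^2)$ modes, so by Proposition \ref{high}, Lemma \ref{T} and \eqref{sph} the total error is $O(X^{6-N})$. The new sum is holomorphic in $|\om|<\varpi$. It is bounded there by a multiple of $\sum(\ell+1)^4\|f_\ml\|_{L^\infty}\lesssim1$. By Cauchy's estimates and integration by parts, its contribution is $O((v\varpi)^{-j})$ for every $j$.

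\item \emph{The finitely many modes $\ell<\ell_0$.} By Proposition \ref{low} and \eqref{Psihat}, their sum equals
\[
\sum_{k\leq j<N}g_{jk}\,\om^j\log^k\om+O(|\om|^{N-1})
\]
with continuous functions $g_{jk}$ on $\Sp$. The remainder contributes $O(\varpi^N)$. In the other terms we may remove $\eta_\varpi$, by the argument of the first item.
\end{enumerate}

For $v>0$ the inverse Fourier transform of $(\om+i0)^s$ is $e^{i\pi s/2}v^{-s-1}/\Gamma(-s)$. Differentiating in $s$, we see that the inverse transform of $\om^j\log^k(\om+i0)$ at large $v$ is
\[
0\quad(k=0),\qquad-(-i)^jj!\,v^{-j-1}\quad(k=1),\qquad O(v^{-j-1}\log^{k-1}v)\quad(k\geq2).
\]

Let $G=\phi|_{\Hp}$. By Proposition \ref{low}, logarithms first occur at $j=n_+-1$, and there only with $k=1$. This proves \eqref{asH} with
\begin{equation}\label{Yplus}
Y_+=-(-i)^{n_+-1}(n_+-1)!\sum_{n_\ml=n_+}B_\ml\,Y_\ml(0).
\end{equation}
For $G=\Psi$ we also use Proposition \ref{transmission}, and obtain
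\[
\Psi=-(r_+-r_-)\,v^{-n_-}Y_-(\theta,\varphi_+)+O(v^{-n_--1+\epsilon})
\]
with
\begin{equation}\label{Yminus}
Y_-=\frac{(-i)^{n_--1}(n_--1)!}{r_+-r_-}\sum_{n_\ml+\delta_{m0}=n_-}\mathfrak t^0_\ml\,B_\ml\,Y_\ml(0).
\end{equation}
Both sums are non-empty, and they are finite because $n_\ml\geq2\ell+3$. Their terms are non-zero multiples of distinct spherical harmonics. So $Y_\pm\neq0$.

It remains to pass to the coordinates $(x,v_-,\theta,\vartheta)$. For $v_-$ in a compact set we have $r-r_-\sim x$, and
\[
L=-2\kappa(r^2+a^2)\,x\rd_x+2\big(a-\Omega(r^2+a^2)\big)\rd_\vartheta=-(r_+-r_-+O(x))\,x\rd_x+O(x)\,\rd_\varphi .
\]
Propositions \ref{interior} and \ref{radiation} give $x\rd_x\phi=-\Psi/(r_+-r_-)+O(x^{1/2})$. If $\tau_0$ in Lemma \ref{reduction} is large enough, then $\phi=\psi$ in the region considered. Since $Y_-$ does not depend on $\tau_0$, this proves \eqref{asCH}. \qed

\begin{remark}[The generic coefficient]
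For $n_+=3$, formula \eqref{Yplus} gives $Y_+=\frac{2M}\pi\int_{\mathcal E}\Box_g\phi\,\mathrm{vol}$. Setting $a=0$ in this expression recovers the constant in \cite[Theorem 1.1]{Hi}.
\end{remark}

\section{Solutions without a tail}\label{sec.rigid}

We use the following classical facts about the analytic wave front set $WF_A$. They apply since $g$ is analytic.

\begin{theorem}[{\cite[Theorems 8.5.6 and 8.6.1]{Ho1}, \cite{Ho2}}]\label{WF}
Let $\Box_g\psi=0$ on an open set. Let $H$ be a real analytic function whose restriction to $\supp\psi$ has a local extremum at $\mathsf p$, with $dH(\mathsf p)\neq0$. Then $dH(\mathsf p)\in WF_A(\psi)$. Moreover, $WF_A(\psi)$ consists of null covectors and is invariant under the null geodesic flow.
\end{theorem}

Throughout this section $\psi$ is admissible and $n_+=\infty$.

\subsection{Vanishing in the exterior at late times}\label{sec.vanish}

For $r\geq R$ we have $W[U,\hat\phi_\ml/E]=d_\ml=0$. For small positive imaginary $\om$ we also have \eqref{outgoing}, and $U$ and $\mathcal J$ are independent by Lemma \ref{matching}. Hence $\hat\phi_\ml(\om,r)=0$ for such $\om$ and $r\geq R$.

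By analyticity and continuity, the same holds for all $\om\in(-\epsilon_0,\epsilon_0)$, an interval which does not depend on $(m,\ell)$. By completeness of the $Y_\ml$, the function $\hat\phi(\om,r,\cdot)$ vanishes on this interval. As it is holomorphic in the upper half plane, it vanishes identically. Thus $\phi=0$ for $r\geq R$, and so $\psi=0$ on $\{r\geq R,\ v\geq v_0\}$.

Suppose that $\supp\psi$ meets $\mathcal E\cap\{v>v_0\}$. On this intersection the function
\[
H=r^*+b(v),\qquad b(v)=-\frac v4-\frac1{v-v_0},
\]
has compact superlevel sets, so it attains a maximum. But $b'>-1/4$, and hence
\[
\rho^2g^{-1}(dH,dH)=(1+2b')\frac{(r^2+a^2)^2}\Delta+a^2b'^2\sin^2\theta>0 .
\]
This contradicts Theorem \ref{WF}. So $\psi=0$ on $\{r\geq r_+,\ v\geq v_0\}$.

\subsection{Smoothness at the Cauchy horizon}

Here we need only the basic energy estimate. By stationarity, on a bounded range of $r$ it bounds the growth of each $H^k$ norm by $e^{C_k\tau}$ on the level sets of $\tau$. It gives the same bound on the level sets of $\tau_-$ in $\{r_-\leq r\leq M\}$, up to and including the null outflow boundary $\CH$.

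Fix $r_1\in(r_-,M)$, and consider a point with $r_1\leq r\leq M$ and $v$ large. There $\tau_-=-v+O(1)$. On $\mathcal M\cap\{\tau=v_0\}$ we have $\tau_-=2r^*+O(1)$. So the past of the point meets $\{\tau=v_0\}$ within $\{r\geq r_+-Ce^{-cv}\}$, for some $c>0$.

The Cauchy data of $\psi$ on $\{\tau=v_0\}$ are smooth and vanish for $r\geq r_+$. After being cut off to $\{r\geq r_+-2Ce^{-cv}\}$, they have $H^k$ norm $O(e^{-Nv})$ for all $k$ and $N$. By the energy estimate, all derivatives of $\psi$ on $\{r_1\leq r\leq M\}$ therefore decay faster than any exponential as $v\to\infty$, that is, as $\tau_-\to-\infty$.

Let $\zeta(r)$ equal $1$ for $r\leq r_1$ and $0$ for $r\geq M$. Write $\mathcal P(\zeta\psi)=\sum_{j\in\mathbb Z}G_j$ using a translation invariant partition of unity, with $G_j$ supported in $\{|\tau_--j|\leq1\}$. The forward solution with source $G_j$ is smooth up to $\CH$. On a given compact subset of $\mathcal M\cup\CH$ it vanishes for large positive $j$. For negative $j$ its $C^k$ norm there is $O(e^{(C_k-N)|j|})$ for every $N$.

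The sum of these solutions is thus smooth on $\mathcal M\cup\CH$. It equals $\zeta\psi$ by uniqueness for the Cauchy problem on $\{r=M\}$. This completes the proof of part A). \qed

\subsection{Data which vanish near the bifurcation sphere}

Suppose in addition that the data vanish near $\mathcal B$. We show that $\psi=0$ in $\mathcal E$, which is the last claim of Theorem \ref{main}.

\underline{Step One: $\psi$ vanishes at early advanced times.} Let $C$ be as in \eqref{speed2}, and suppose that $\mathcal S=\supp\psi\cap\mathcal E\cap\{v<-C\}$ is not empty. By \eqref{speed2}, $v_-\geq-C$ on $\mathcal S$. So the function
\[
H=v_-+b(v),\qquad b(v)=-\frac v2-\frac1{v+C},
\]
has compact sublevel sets in $\mathcal S$, and attains its minimum at a point $\mathsf p$. By Theorem \ref{WF}, the covector $dH=(b'-1)\,dt+(b'+1)\,dr^*$ at $\mathsf p$ lies in $WF_A(\psi)$ and is null. By \eqref{metric},
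\[
0=4b'\frac{(r^2+a^2)^2}\Delta+(b'-1)^2a^2\sin^2\theta ,
\]
so that $-1/2<b'\leq0$ at $\mathsf p$. The null geodesic with initial covector $dH(\mathsf p)$ therefore starts with $\dot t>0$ and $\dot r>0$. It has zero angular momentum, and conservation of Carter's constant gives
\[
\rho^4\dot r^2=(b'(\mathsf p)-1)^2\big((r^2+a^2)^2-a^2\sin^2\theta(\mathsf p)\,\Delta\big)>0\qquad\text{for all }r\geq r_+ .
\]
So $r\to\infty$ along the geodesic while $t$ increases, and it enters $\mathcal E\cap\{v>v_0\}$. There $\psi=0$ by Section \ref{sec.vanish}. This contradicts the invariance of $WF_A(\psi)$. Hence $\psi|_{\mathcal E}$ is supported in $\{-C\leq v\leq v_0\}$.

\underline{Step Two: the moments vanish.} The moments $\psi_k=\int v^k\psi\,dv$ are now well defined and smooth on $[r_+,\infty)\times\Sp$. The isometry $(t,\varphi)\mapsto(-t,-\varphi)$ takes $\psi$ to an admissible solution whose support in $\mathcal E$ has bounded $t-r^*$. For large $r$ that support has large $v$. Lemma \ref{reduction} and \eqref{H2}, applied to the reflected solution, give $|\psi_k|\lesssim_kr^{-1}$.

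Suppose that some moment is non-zero, and let $k$ be the least such index. Integrating $v^k\mathcal P\psi=0$ in $v$ shows that $\psi_k$ is a stationary solution of the wave equation. By Section \ref{sec.sep}, each of its spherical harmonic coefficients is a multiple of the polynomial $u_\ml(0,r)$. Since $\psi_k\to0$ as $r\to\infty$, all these coefficients vanish, a contradiction.

So all moments vanish. As $\psi|_{\mathcal E}$ has bounded support in $v$, it is zero. This completes the proof of Theorem \ref{main}. \qed

\end{document}
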